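\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\sM}{\mathcal M}
\newcommand{\Ybar}{\overline Y}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Zero-Cycles on Fano Varieties over Local Fields]
{On Zero-Cycles for Fano Varieties over Local Fields of Positive
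Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every local field $K$ of characteristic $p>0$, we construct a
smooth Fano variety $X$ such that $X(K)$ is Zariski dense and no two
distinct points of $X(K)$ are rationally equivalent. Thus $X$ has
uncountably many $R$-equivalence classes, its Chow group of zero-cycles
of degree zero is uncountable, and it receives no non-constant map from
$\P^1_K$. Both finiteness properties also fail for Fano varieties with
good reduction, in examples where we determine $R$-equivalence
completely. Over the function field of a curve, the same construction
gives Fano varieties for which weak approximation fails at every place.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a field $K$. Two points of
$X(K)$ are $R$-equivalent if one can pass from one to the other by
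finitely many steps $f(0)\mapsto f(\infty)$, with $f:\P^1_K\to X$.
Such points have the same class in the Chow group, so that there are maps
\begin{equation}\label{maps}
X(K)\longrightarrow X(K)/R\longrightarrow \CH_0(X).
\end{equation}
We write $A_0(X)\subset\CH_0(X)$ for the subgroup of degree zero.

Assume that $K$ is a non-archimedean local field and that $X$ is
geometrically separably rationally connected. Koll\'ar \cite{K2} proved
that every $K$-point lies on a rational curve defined over $K$, that the
$R$-equivalence classes are open, and hence that $X(K)/R$ is finite. If
$X$ has a smooth and separably rationally connected reduction, then
$X(K)/R$ can be computed on the special fibre, and $A_0(X)=0$
(\cite{K3}, \cite{KS}). Over $p$-adic fields, $A_0(X)$ is conjectured to
be finite whatever the reduction (see \cite{CT}).

Fano varieties are rationally chain connected in all characteristics
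(\cite{Ca}, \cite{KMM}). In characteristic $0$, Koll\'ar's finiteness
theorem therefore applies to them. In characteristic $p$, it would apply
if they were separably rationally connected, but Waldron and Witaszek
\cite{WW} have found a smooth Fano fourfold in characteristic $2$ which
is not. This leaves the question whether the arithmetic statements
themselves hold for Fano varieties. Some do: Esnault's theorem \cite{Es}
that a Fano variety over a finite field has a rational point needs no
separability.

Our main result shows that over local fields the answer is negative, for
every $p$, and that both maps in \eqref{maps} can be injective.

\begin{thm}\label{Main}
Let $K$ be a local field of characteristic $p>0$. There exists a smooth
Fano variety $X$ over $K$, of dimension $2p^2+p-2$ and geometric Picard
number one, such that $X(K)$ is Zariski dense and the map
$$X(K)\longrightarrow\CH_0(X)$$
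is injective. In particular, $X(K)/R$ and $A_0(X)$ are uncountable, and
every morphism $\P^1_K\to X$ is constant.
\end{thm}

The variety $X$ is a hypersurface in a quotient $Y$ of an open subset of
$\P^n$ by a foliation of rank one. We describe $Y$ in section
\ref{SQuot}. In section \ref{SInv}, we attach to each $\F_p$-rational
hyperplane of $\P^n$ a rational function on $Y$ whose divisor is
divisible by $p$. The values of these functions modulo $p$-th powers are
invariant under rational equivalence. The key observation is that a point
of $Y$ which does not lift to $\P^n$ can be recovered from these values
(Proposition \ref{Separate}). In section \ref{SFano}, we cut out smooth
Fano varieties in $Y$. In section \ref{SProof}, we choose one which has
rational points, none of which lifts.

\medskip
Two further applications are given in section \ref{SAppl}. The first one
shows that good reduction does not restore finiteness.

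\begin{thm}\label{Good}
Let $n>2p^2$, and let $k$ be a field of characteristic $p$ which is
algebraically closed, or finite and sufficiently large. Put $O=k[[t]]$
and $K=k((t))$. There exists a smooth Fano variety $X_0$ of dimension
$n-1$ over $k$ such that $X=X_0\otimes_kK$ has the following properties.
\begin{enumerate}
\item[(i)] There is a non-empty open and dense subset
$X^\circ(K)\subset X(K)$, each point of which is rationally equivalent to
no other point of $X(K)$.
\item[(ii)] There is a surjective homomorphism
$$A_0(X)\longrightarrow (O^*/O^{*p})^M,\qquad M=\binom{n+p-1}{p-1}.$$
\item[(iii)] If $n$ is large in terms of $p$, the complement of
$X^\circ(K)$ is a single $R$-equivalence class, and $A_0(X)$ is killed by
$p$.
\end{enumerate}
\end{thm}

The second one concerns function fields of curves. Hassett and Tschinkel
\cite{HT} proved that a rationally connected variety over the function
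field of a complex curve satisfies weak approximation at the places of
good reduction. For Fano varieties in characteristic $p$, we obtain the
opposite behaviour.

\begin{thm}\label{Weak}
Let $X_0$ be the variety of Theorem \ref{Good}, and let $K$ be the
function field of a curve over $k$. Then $X_0(K)$ is non-empty, and it is
nowhere dense in $X_0(K_v)$ for every place $v$ of $K/k$.
\end{thm}

We do not settle the related question whether every smooth Fano variety
over the function field of a curve over an algebraically closed field has
a rational point. This is known in the separably rationally connected
case \cite{dJS}, and our construction cannot give a counterexample
(Remark \ref{Tsen}). Our results say nothing about $p$-adic fields.

\medskip
The closest earlier work is \cite{WW}. The idea of obtaining a smooth
Fano variety as an invariant divisor in a quotient by a foliation, chosen
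so as to miss the singular points, is taken from there. So is the
resulting ample subsheaf of the cotangent bundle. The derivation that we
use is theirs when $p=2$, and goes back to Hirokado \cite{Hi}; the general
theory of such quotients is in \cite{Ek}. Evaluating torsors to
distinguish $R$-equivalence classes is the method of Colliot-Th\'el\`ene
and Sansuc \cite{CS}. Differential forms in characteristic $p$ were used
against rational curves by Koll\'ar \cite{K1}, and against the triviality
of $\CH_0$ by Totaro \cite{To}. The finiteness statement behind Theorem
\ref{Weak} is in the spirit of Samuel's theorem \cite{Sa} on curves over
function fields. For Brauer--Manin obstructions arising from a related
pathology, see \cite{BV}.

\bigskip
\noindent\textit{Notations and conventions:} All fields have
characteristic $p$. A Fano variety is smooth, projective and
geometrically connected, with ample anticanonical bundle. For a field
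$L$, we write $\Omega^1_L=\Omega^1_{L/\F_p}$; the kernel of
$d:L\to\Omega^1_L$ is $L^p$. Over a complete discretely valued field $K$,
sets of $K$-points carry the topology defined by the valuation, unless
the Zariski topology is specified. We use two standard consequences of
the implicit function theorem. A smooth morphism induces an open map on
$K$-points. If $X$ is smooth and irreducible, the $K$-points of a
non-empty Zariski open subset are dense in $X(K)$.

\section{A quotient of projective space}\label{SQuot}

In this section and the next one, the ambient varieties are defined over
$\F_p$, and $n\ge2$.

\subsection{}\label{DefY}
Let $S=\F_p[x_0,\dots,x_n]$, and set
$$D=\sum_{i=0}^n x_i^p\frac{\partial}{\partial x_i},\qquad
z_i=x_i^p,\qquad w_{ij}=x_ix_j^p-x_jx_i^p .$$
The kernel $S^D$ of $D$ is a graded subring containing the $z_i$ and the
$w_{ij}$. As $S^p\subset S^D\subset S$, it is finitely generated, and the
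Frobenius endomorphism of $\P^n$ factors into finite universal
homeomorphisms
$$\P^n\xrightarrow{\ \varphi\ }\Ybar:=\Proj S^D\xrightarrow{\ z\ }\P^n .$$
Let $U\subset\P^n$ be the complement of the finite set $\P^n(\F_p)$, and
let $Y=\varphi(U)$. If $x_i\ne0$ and $w_{ij}=0$ for all $j$ at some
point, then all the $x_j/x_i$ lie in $\F_p$ at that point. Hence $Y$ is
the union of the affine open subsets $Y_{ij}=\{z_iw_{ij}\ne0\}$, for
$i\ne j$. These are permuted transitively by the permutations of the
coordinates, so it suffices to make local computations on $Y_{01}$.

Write $Y_{01}=\Spec B$ and $\varphi^{-1}(Y_{01})=\Spec A$. For
$1\le j\le n$, put
$$r_j=\frac{x_j}{x_0},\quad s_j=r_j^p-r_j=\frac{w_{0j}}{x_0^{p+1}},\quad
R_j=r_j^p,\quad a_j=\frac{s_j}{s_1},\quad u=s_1^p .$$
In particular $a_1=1$. Then $A=\F_p[r_1,\dots,r_n,s_1^{-1}]$, and $B$ is
the kernel of the derivation $\delta=x_0^{1-p}D$ of $A$, which satisfies
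$$\delta(r_j)=s_j,\qquad \delta(s_j)=-s_j .$$

\begin{lem}\label{Chart}
One has $A=B[s_1]/(s_1^p-u)$, and
\begin{equation}\label{eqB}
B=B_0[R_1,\dots,R_n]/(R_j^p-R_j-a_j^pu)_{1\le j\le n},
\end{equation}
where $B_0=\F_p[u^{\pm1},a_2,\dots,a_n]$. Thus $Y$ is smooth,
$u,a_2,\dots,a_n$ are \'etale coordinates on $Y_{01}$, and
$\varphi:U\to Y$ is finite and flat of degree $p$.
\end{lem}

\begin{proof}
Let $B'\subset B$ be the subring generated by $B_0$ and the $R_j$. Since
$r_j=R_j-a_js_1$ and $s_1^{-1}=u^{-1}s_1^{p-1}$, we have
$A=\sum_{i=0}^{p-1}B's_1^i$. The derivation $\delta$ acts on $B's_1^i$ as
multiplication by $-i$. Hence the sum is direct and $B'=B$, which proves
the first assertion.

The ring $A$ is free of rank $p^n$ over
$A_0=\F_p[s_1^{\pm1},a_2,\dots,a_n]$, being given by the Artin--Schreier
equations $r_j^p-r_j=a_js_1$. By the first assertion,
$A=B\otimes_{B_0}A_0$. By faithfully flat descent, $B$ is locally free of
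rank $p^n$ over $B_0$. The right hand side of \eqref{eqB} is free of the
same rank and surjects onto $B$, so it is equal to $B$.
\end{proof}

The element $h=w_{01}/z_0=x_0s_1$ is invariant, homogeneous of degree
one, and invertible over $Y_{01}$. It follows that the sheaves $\sO_Y(m)$
defined by the grading of $S^D$ are the powers of a line bundle
$\sO_Y(1)$, and that $\varphi^*\sO_Y(m)=\sO_U(m)$.

\begin{defn}\label{DefCirc}
For a field $L$, let $Y^\circ(L)=Y(L)\setminus\varphi(U(L))$. If $X$ is a
subscheme of $Y_L$, let $X^\circ(L)=X(L)\cap Y^\circ(L)$.
\end{defn}

By Lemma \ref{Chart}, for $y\in Y_{01}(L)$ we have
\begin{equation}\label{Lift}
y\in Y^\circ(L)\iff u(y)\notin L^p\iff \dlog u(y)\ne0\text{ in }\Omega^1_L .
\end{equation}

\section{An invariant of zero-cycles}\label{SInv}

For a scheme $Z$, let $\Gamma(Z)$ be the group of global sections of the
Zariski sheaf $\sO_Z^*/\sO_Z^{*p}$. It is contravariant in $Z$. An
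element $g\in\Gamma(Z)$ has a value $g(y)\in L^*/L^{*p}$ at each point
$y\in Z(L)$. It also defines a global form $\dlog g$ in
$\Omega^1_{Z/\F_p}$, and $y^*\dlog g=\dlog g(y)$.

The following lemma is a standard form of Weil reciprocity. We include
the proof because the curves involved need not be smooth.

\begin{lem}\label{Recip}
Let $Z$ be a proper scheme over a field $K$, and $g\in\Gamma(Z)$. The
formula
$$\sum_x m_x[x]\longmapsto\prod_x N_{K(x)/K}(g(x))^{m_x}$$
defines a homomorphism $e_g:\CH_0(Z)\to K^*/K^{*p}$.
\end{lem}

\begin{proof}
The formula is compatible with the proper push-forward of zero-cycles.
So we may assume that $Z$ is a regular integral projective curve, and we
must show that the value on $\dv(f)$ is trivial when $f:Z\to\P^1_K$ is
finite.

Represent $g$ at the generic point by $\gamma\in K(Z)^*$. The divisor of
$\gamma$ is divisible by $p$. By the approximation theorem, we can
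multiply $\gamma$ by a $p$-th power so that it becomes a unit at all the
points above $0$ and $\infty$. As $Z$ is normal, $\gamma$ then represents
$g$ near these points. Let $\nu\in K(\P^1)^*$ be the norm of $\gamma$.
Since $f$ is finite and flat, the value on $\dv(f)$ is the class of
$\nu(0)/\nu(\infty)$. But $\dv(\nu)=f_*\dv(\gamma)$ is divisible by $p$,
so that $\nu=c\,\nu_1^p$ with $c\in K^*$ and $\nu_1\in K(\P^1)^*$. Hence
$\nu(0)/\nu(\infty)\in K^{*p}$.
\end{proof}

\subsection{}\label{Defg}
Let $\ell=\sum c_ix_i$ be a non-zero linear form with coefficients in
$\F_p$. Then $\ell(z)=\ell^p$ is a section of $\sO_Y(p)$. For a non-zero
rational section $h$ of $\sO_Y(1)$, consider the rational function
$$g_\ell=h^p/\ell(z)\in\F_p(Y)^* .$$
Its class modulo $p$-th powers does not depend on $h$.

\begin{lem}\label{Forms}
The class of $g_\ell$ defines an element of $\Gamma(Y)$. On $Y_{01}$, the
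form $\theta_\ell=\dlog g_\ell$ is given by
\begin{equation}\label{eqTheta}
\theta_\ell=\ell(1,R_1,\dots,R_n)^{p-1}\,\dlog u .
\end{equation}
\end{lem}

\begin{proof}
Put $\lambda=\ell(1,R_1,\dots,R_n)$ and $b=\sum_{j\ge1}c_ja_j$. Taking
$h=x_0s_1$, we get $g_\ell=u/\lambda$. By \eqref{eqB},
\begin{equation}\label{eqAS}
\lambda^p-\lambda=b^pu .
\end{equation}
If $c_1=\dots=c_n=0$, then $g_\ell$ is a unit on $Y_{01}$. Otherwise
$b\ne0$, and $g_\ell=(\lambda^{p-1}-1)/b^p$. Thus $g_\ell$ is a unit where
$\lambda\ne0$, and the product of a unit and a $p$-th power where
$\lambda^{p-1}\ne1$. These two open sets cover $Y_{01}$. As $Y$ is normal,
a unit which is a $p$-th power in $\F_p(Y)$ is the $p$-th power of a unit.
So the local units glue to an element of $\Gamma(Y)$.

Differentiating \eqref{eqAS} gives
$d\lambda=-(\lambda^p-\lambda)\dlog u$. Therefore
$$\theta_\ell=\dlog u-\dlog\lambda=\lambda^{p-1}\dlog u .\qedhere$$
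\end{proof}

\begin{prop}\label{Separate}
Let $L$ be a field, $y\in Y^\circ(L)$ and $y'\in Y(L)$. If
$g_\ell(y)=g_\ell(y')$ in $L^*/L^{*p}$ for all $\ell$, then $y=y'$.
\end{prop}

\begin{proof}
Apply \eqref{eqTheta} in a chart containing $y$, and in a chart
containing $y'$. We obtain vectors $\zeta,\zeta'\in L^{n+1}$ representing
$z(y)$ and $z(y')$, and forms $\beta,\beta'\in\Omega^1_L$, such that
$$\ell(\zeta)^{p-1}\beta=\ell(\zeta')^{p-1}\beta'\qquad\text{for all }\ell.$$
By \eqref{Lift}, $\beta\ne0$. Choosing $\ell$ with $\ell(\zeta)\ne0$, we
see that $\beta'=c\beta$ for some $c\in L^*$. The polynomial
$$\Big(\sum_i\zeta_iT_i\Big)^{p-1}-c\Big(\sum_i\zeta'_iT_i\Big)^{p-1}
\in L[T_0,\dots,T_n]$$
therefore vanishes on $\F_p^{n+1}$. Its degree in each variable is less
than $p$, so it is zero. By unique factorization, $\zeta$ and $\zeta'$
are proportional, that is $z(y)=z(y')$. As $z$ is a universal
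homeomorphism, it is injective on $L$-points.
\end{proof}

Combining this with Lemma \ref{Recip}, we obtain:

\begin{cor}\label{Alone}
Let $K$ be a field, and $X\subset Y_K$ a closed subscheme which is proper
over $K$. A point of $X^\circ(K)$ is rationally equivalent on $X$ to no
other point of $X(K)$.\qed
\end{cor}

The forms $\theta_\ell$ also give the canonical bundle of $Y$.

\begin{cor}\label{Canon}
The $\theta_\ell$ generate a line subbundle $\sM\subset\Omega^1_Y$, with
basis $du$ on $Y_{01}$. One has
$$\sM\cong\sO_Y(p(p-1)),\qquad
\varphi^*\omega_Y\cong\sO_U\big(-n-1+(p-1)^2\big).$$
\end{cor}

\begin{proof}
By \eqref{eqTheta}, $\sM$ is a line subbundle, generated by
$\theta_{x_i}$ where $z_i\ne0$, and
$\theta_{x_j}=(z_j/z_i)^{p-1}\theta_{x_i}$. This gives the first
isomorphism. The derivations $x_i^{1-p}D$ generate a line subbundle
$\sF\cong\sO_U(1-p)$ of $T_U$. In the \'etale coordinates
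$s_1,a_2,\dots,a_n$, it is generated by $\partial/\partial s_1$, and
$u=s_1^p$. Hence the sequence
$$0\to\varphi^*\sM\to\varphi^*\Omega^1_Y\to\Omega^1_U\to\sF^{-1}\to0$$
is exact. Taking determinants, we get
$\varphi^*\omega_Y\cong\varphi^*\sM\otimes\omega_U\otimes\sF$.
\end{proof}

\section{Fano hypersurfaces}\label{SFano}

We now look for smooth projective hypersurfaces in $Y$. It is essential
that their degree be independent of $n$.

\subsection{}\label{DefW}
Let $d=p(p+2)$. Let $W\subset S^D_d$ be the subspace spanned by the
monomials of degree $p+2$ in the $z_i$, and by the products of one $z_i$
with a monomial of degree $p$ in the $w_{jk}$. For a field $K$ and a
non-zero $F\in W_K=W\otimes K$, let
$$H_F\subset\P^n_K,\qquad X_F\subset Y_K$$
be the zero schemes of $F$. We say that $F$ is \emph{admissible} if $H_F$
contains no point of $\P^n(\F_p)$ and $X_F$ is smooth over $K$. In this
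case, $H_F=\varphi^{-1}(X_F)$ is finite and flat of degree $p$ over $X_F$,
and
\begin{equation}\label{Decomp}
X_F(K)=\varphi(H_F(K))\sqcup X_F^\circ(K).
\end{equation}

\begin{prop}\label{Fano}
\textup{(i)} The admissible forms contain a dense Zariski open subset of
the affine space $W$.

\textup{(ii)} If $F$ is admissible and $n>2p^2$, then $X_F$ is a Fano
variety of dimension $n-1$ and geometric Picard number one.
\end{prop}

\begin{proof}
The section $\sigma=z_0w_{01}^p$ generates $\sO_Y(d)$ on $Y_{01}$. The
space $\sigma^{-1}W$ contains $1,R_1,a_2,\dots,a_n$, and $dR_1=-du$ by
\eqref{eqB}. Hence $W$ generates the $1$-jets of $\sO_Y(d)$ at every
geometric point. The pairs $(y,F)$ such that $F$ vanishes to order two at
$y$ thus form a subscheme of codimension $n+1$ in $Y\times W$, which does
not dominate $W$. Moreover $W$ contains the $z_i^{p+2}$, so that a general
$F$ vanishes at no point of $\P^n(\F_p)$. This proves (i).

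If $F$ is admissible, $X_F$ is the whole zero scheme of $F$ in
$\Ybar_K$, so it is projective. It is geometrically connected because
$H_F$ is. By adjunction and Corollary \ref{Canon},
$$\varphi^*\omega_{X_F}\cong\sO_{H_F}\big(-n-1+(p-1)^2+d\big)
=\sO_{H_F}(2p^2-n).$$
Ampleness descends along finite surjective morphisms of proper schemes,
so $X_F$ is Fano. Finally, over an algebraic closure of $K$, the Picard
group of the hypersurface $H_F$ is $\Z$, since $\dim H_F\ge3$
\cite[XII, 3.7]{SGA}. Taking norms shows that the kernel of
$\Pic X_F\to\Pic H_F$ is killed by $p$.
\end{proof}

\begin{lem}\label{NonZero}
Let $F\in W_K$ be admissible, and $X=X_F$.

\textup{(i)} The map $\sM|_X\to\Omega^1_{X/K}$ is injective as a map of
sheaves.

\textup{(ii)} If $K=k((t))$ for some field $k$, then $X^\circ(K)$ is open
and dense in $X(K)$.
\end{lem}

\begin{proof}
As $X$ is integral, the map in (i) is injective or zero. If it were zero,
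the subbundle $\sM|_X$ of $\Omega^1_{Y_K/K}|_X$ would lie in the conormal
bundle $\sO_X(-d)$. This is impossible, because $\sM|_X$ is globally
generated and $\sO_X(-d)$ has no non-zero section.

Assertion (ii) can be checked on each chart, say $X\cap Y_{01}$. The
subfield $K^p\subset K$ is closed and has empty interior. By
\eqref{Lift}, $X^\circ(K)$ is therefore open. By (i), the morphism
$u:X\cap Y_{01}\to\mathbb A^1_K$ is smooth on a dense Zariski open subset.
So $u$ is an open map on a dense open subset of $(X\cap Y_{01})(K)$, and
no non-empty open subset can be mapped into $K^p$.
\end{proof}

\section{Proof of the main theorem}\label{SProof}

Let $K=\F_q((t))$. In view of \eqref{Decomp} and Corollary \ref{Alone},
we need a form $F$ for which $X_F$ has a rational point while $H_F$ has
none.

\begin{lem}\label{Choice}
Let $n+1=p(2p+1)$. There exists an admissible $F\in W_K$ such that
$H_F(K)=\emptyset$ and $X_F(K)\ne\emptyset$.
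\end{lem}

\begin{proof}
Let $N$ be the norm form of the unramified extension of $K$ of degree
$p+2$. Its non-zero values have valuations divisible by $p+2$. Hence the
form $N(\xi)+tN(\xi')$, in $2p+4$ variables, has no non-trivial zero over
$K$. Setting three variables equal to zero, we get a form $G$ of degree
$p+2$ in $2p+1$ variables with the same property.

Rename the coordinates as $x_{i,j}$, with $1\le i\le2p+1$ and
$0\le j\le p-1$, in such a way that $x_0=x_{1,0}$ and $x_1=x_{1,1}$. Put
$$L_i=t\,z_{i,0}-z_{i,1}+\sum_{j=2}^{p-1}t^jz_{i,j},\qquad
F_0=G(L_1,\dots,L_{2p+1})\in W_K .$$
If $x\in K^{n+1}$ is a zero of $F_0$, then all the $L_i$ vanish at
$z_{i,j}=x_{i,j}^p$. As $1,t,\dots,t^{p-1}$ are linearly independent over
$K^p$, this forces $x=0$. Thus $H_{F_0}(K)=\emptyset$. Since $\P^n(K)$ is
compact, there is an open neighbourhood $\mathcal V$ of $F_0$ in $W_K$
such that $H_F(K)=\emptyset$ for all $F\in\mathcal V$.

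On the other hand, the equations \eqref{eqB} are satisfied by
$$u=t^p-t,\qquad
(R_{i,j},a_{i,j})=
\begin{cases}
(1,0)&\text{if }j=0,\ i\ne1,\\
(t,1)&\text{if }j=1,\\
(0,0)&\text{if }j\ge2 .
\end{cases}$$
This defines a point $y_0\in Y_{01}(K)$ at which all the $L_i$ vanish. So
$F_0$ vanishes at $y_0$ to order at least two. Choose $\varepsilon\in K^*$
so small that
$$F_1=F_0+\varepsilon\,(z_1-tz_0)\,w_{01}^p$$
lies in $\mathcal V$. With $\sigma=z_0w_{01}^p$ as before, the function
$F_1/\sigma$ on $Y_{01,K}$ vanishes at $y_0$. Its differential there,
relative to $K$, is $\varepsilon\,dR_1\ne0$.

Consequently the universal hypersurface
$\{(y,F):F(y)=0\}\subset (Y\times W)_K$ is smooth over $W_K$ at
$(y_0,F_1)$. It follows that $X_F(K)\ne\emptyset$ for all $F$ in some open
neighbourhood $\mathcal V'\subset\mathcal V$ of $F_1$. By Proposition
\ref{Fano} (i), $\mathcal V'$ contains an admissible form.
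\end{proof}

\subsection{}\textit{Proof of Theorem \ref{Main}.}
Let $F$ be given by Lemma \ref{Choice}, and let $X=X_F$. We have
$n=2p^2+p-1>2p^2$. By Proposition \ref{Fano}, $X$ is a Fano variety of
dimension $2p^2+p-2$ and geometric Picard number one. As $X$ is smooth
and irreducible and has a $K$-point, $X(K)$ is uncountable and Zariski
dense.

Since $H_F(K)=\emptyset$, we have $X(K)=X^\circ(K)$ by \eqref{Decomp}.
Corollary \ref{Alone} then shows that $X(K)\to\CH_0(X)$ is injective.
Hence $X(K)/R$ and $A_0(X)$ are uncountable. A morphism $\P^1_K\to X$
sends all the $K$-points of $\P^1$ to the same point, so it is constant.
\hfill$\Box$

\section{Applications and examples}\label{SAppl}

Let $n>2p^2$, and let $k$ be algebraically closed, or finite and
sufficiently large. By Proposition \ref{Fano} (i), there is an admissible
$F\in W_k$. We put $X_0=X_F$ and $H_0=H_F$. Since $d\le2p^2<n$, the
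hypersurface $H_0$ has a $k$-point; for finite $k$, this is the theorem of
Chevalley and Warning. Hence $X_0(k)\ne\emptyset$.

The powers $\ell^{p-1}$ span $S_{p-1}$. Indeed, the multinomial
coefficients in degree $p-1$ are prime to $p$, and a non-zero polynomial
of degree $p-1$ does not vanish on all of $\F_p^{n+1}$. We fix
$\ell_1,\dots,\ell_M$ such that the $\ell_i^{p-1}$ form a basis of
$S_{p-1}$, and we write $g_i=g_{\ell_i}$, $\theta_i=\theta_{\ell_i}$.

\begin{lem}\label{Indep}
The images of $\theta_1,\dots,\theta_M$ in $H^0(X_0,\Omega^1_{X_0/k})$ are
linearly independent over $k$.
\end{lem}

\begin{proof}
By Lemma \ref{NonZero} (i), it suffices to prove that they are
independent as sections of $\sM|_{X_0}$. Under the isomorphism of
Corollary \ref{Canon}, their pull-backs to $H_0$ are the restrictions of
the linearly independent forms $\ell_i^{p(p-1)}$. As $p(p-1)<d$, no
non-zero form of degree $p(p-1)$ vanishes on the scheme $H_0$.
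\end{proof}

\begin{lem}\label{Lines}
Let $K\supset k$ be a $C_2$ field, $H=H_0\otimes_kK$, and assume that
$n-1>2d\,(d!)^2$. Then $H(K)$ is a single $R$-equivalence class, and
$A_0(H)=0$.
\end{lem}

\begin{proof}
Let $L/K$ be a finite extension. Then $L$ is $C_2$, and any $r$ forms of
the same degree $e$ in more than $re^2$ variables have a common
non-trivial zero over $L$ (\cite{La}, \cite{Na}).

Let $x,x'\in L^{n+1}$ represent distinct points of $H(L)$, and let $V$ be
a complement to $Lx+Lx'$. The identities
$$F(\alpha x+\beta v)=F(\alpha x'+\beta v)=0\quad\text{in }L[\alpha,\beta]$$
amount to the vanishing of $2d$ forms in $v\in V$, of degrees between $1$
and $d$. Replacing each form by a suitable power, we may assume that they
all have degree $d!$. As $\dim V=n-1$, there is a solution $v\ne0$. So the
two points are joined in $H_L$ by two lines meeting at an $L$-point.

For $L=K$, this is the first assertion. For the second one, fix
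$x\in H(K)$, and let $P$ be a closed point of $H$ with residue field $L$.
The $L$-point defined by $P$ is rationally equivalent to $x$ on $H_L$.
Pushing forward to $H$, we get $[P]=[L:K]\,[x]$.
\end{proof}

\subsection{}\textit{Proof of Theorem \ref{Good}.}
As $X(K)\ne\emptyset$, assertion (i) follows from Lemma \ref{NonZero} (ii)
and Corollary \ref{Alone}.

For (ii), consider the homomorphism
$$e=(e_{g_1},\dots,e_{g_M}):A_0(X)\longrightarrow(K^*/K^{*p})^M$$
given by Lemma \ref{Recip}. A closed point of $X$ with residue field $L$
extends to a point of $X_0$ with values in the valuation ring of $L$. The
values of the $g_i$ at it are therefore represented by units. So the image
of $e$ is contained in $(O^*/O^{*p})^M$. Since $k$ is perfect, it remains
to show that the image contains the classes of $(1+tO)^M$.

By Lemma \ref{Indep}, there exist a finite extension $k'/k$, points
$y_1,\dots,y_M$ of $X_0(k')$, and tangent vectors $v_j$ at $y_j$, such that
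the matrix $(\theta_i(v_j))$ is invertible. The norm
$1+tk'[[t]]\to1+tk[[t]]$ is surjective, and $e$ transforms the push-forward
of cycles into the norm. We may therefore assume that $k'=k$.

Choose arcs $\gamma_j:\Spec k[[\tau]]\to X_0$ through $y_j$, with tangent
vector $v_j$. The pull-back $\gamma_j^*g_i$ is represented by a power
series
$$G_{ij}(\tau)=1+\theta_i(v_j)\,\tau+\cdots .$$
For $\tau_1,\dots,\tau_M\in tO$, we have points $\gamma_j(\tau_j)\in X(K)$,
and
$$e\Big(\sum_j\big([\gamma_j(\tau_j)]-[y_j]\big)\Big)
=\Big(\prod_jG_{ij}(\tau_j)\Big)_{1\le i\le M}.$$
By the formal inverse function theorem, the right hand side defines a
bijection $(tO)^M\to(1+tO)^M$. This proves (ii).

Finally, the field $K=k((t))$ is $C_2$ \cite{La}. Assume that
$n-1>2d\,(d!)^2$, and put $H=H_0\otimes_kK$. By \eqref{Decomp} and Lemma
\ref{Lines}, all the points of $X(K)\setminus X^\circ(K)$ are
$R$-equivalent, and by (i) they form a whole class. As $H\to X$ is finite
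and flat of degree $p$, multiplication by $p$ on $A_0(X)$ factors through
$A_0(H)=0$. This proves (iii).\hfill$\Box$

\medskip
Over the function field of a curve, the points which do not lift are
finite in number.

\begin{prop}\label{Mordell}
Let $K$ be the function field of a curve over a perfect field, let
$F\in W_K$ be admissible, and $X=X_F$. Then $X^\circ(K)$ is finite, and
$X(K)$ is nowhere dense in $X(K_v)$ for every place $v$.
\end{prop}

\begin{proof}
Choose a smooth affine curve $C$ with function field $K$, such that $F$
has coefficients in $\sO(C)$ and takes unit values on
$\F_p^{n+1}\setminus\{0\}$. The zero scheme of $F$ in $\Ybar\times C$ is
proper over $C$, and is contained in $Y\times C$. So every $y\in X(K)$
extends to a morphism $C\to Y$, and the values $g_\ell(y)$ lie in
$\Gamma(C)\subset K^*/K^{*p}$.

There is an exact sequence
$$0\to\sO(C)^*/\sO(C)^{*p}\to\Gamma(C)\to\Pic(C)[p].$$
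The first group is finite, because the field of constants is perfect and
the units are finitely generated modulo constants. The last one is finite
too: if $\overline C$ is the smooth completion of $C$, then $\Pic(C)$ is
the quotient of $\Pic(\overline C)$ by a finitely generated subgroup, and
$\Pic(\overline C)[p]$ is finite. Thus $\Gamma(C)$ is finite. As there are
finitely many forms $\ell$, Proposition \ref{Separate} shows that
$X^\circ(K)$ is finite.

By \eqref{Decomp}, the other points of $X(K)$ lie in
$X(K_v)\setminus X^\circ(K_v)$. This set is closed and nowhere dense by
Lemma \ref{NonZero} (ii). Since $X(K_v)$ has no isolated point, it remains
nowhere dense when finitely many points are added.
\end{proof}

\subsection{}\textit{Proof of Theorem \ref{Weak}.}
We have seen that $X_0(k)\ne\emptyset$. The other assertion is Proposition
\ref{Mordell}, applied to $F\in W_k\subset W_K$.\hfill$\Box$

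\begin{rmk}\label{Tsen}
If $K$ is a $C_1$ field, $n>2p^2$ and $F\in W_K$ is admissible, then
$H_F(K)\ne\emptyset$ because $d\le n$. Hence $X_F(K)\ne\emptyset$. So all
the Fano varieties constructed here have rational points over $C_1$
fields. Lemma \ref{Choice} depends on the fact that a local field is not
$C_1$.
\end{rmk}

\end{document}
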